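\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dt}{\partial_t}
\newcommand{\hb}{\widehat\beta}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}\quad}

\title{Existence of solutions to the obstacle problem\\
for the wave equation and to a hyperbolic\\
phase field system with singular potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a wave equation whose unknown is confined to a convex set by a singular
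potential, possibly coupled with a heat equation. Particular cases are the membrane
vibrating against an obstacle and the Caginalp system with inertia and a logarithmic
or double obstacle potential. In every space dimension and for all data of finite
energy, we prove that the Yosida approximations converge, along a subsequence, to a
global solution. The main point is that the limiting reaction obeys the constitutive
law; in particular, an obstacle exerts a force only where it is touched.
No damping and no smallness of the inertia are needed.
\end{abstract}

\section{Introduction}

The subject of this paper is the system
\begin{align}
 &\dt(\theta+\ell\cdot\ph)-\Delta\theta=0, \label{I1}\\
 &\dt^2\ph+\gamma\,\dt\ph-\Delta\ph+\xi+\pi(\ph)=\ell\,\theta+f,
 \qquad \xi\in\beta(\ph), \label{I2}
\end{align}
posed in a bounded domain $\Omega\subset\R^d$, $d\ge2$, with boundary $\Gamma$,
under the conditions
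\begin{align}
 &\partial_\nu\theta=0\quad\text{and}\quad
 \text{either }\ \partial_\nu\ph=0\ \text{ or }\ \ph=\ph_0\quad\text{on }\Gamma,
 \label{I3}\\
 &\theta(0)=\theta_0,\qquad\ph(0)=\ph_0,\qquad\dt\ph(0)=\ph_1. \label{I4}
\end{align}
The unknown $\theta$ is scalar, while $\ph$ and $\xi$ take values in $\R^N$.
The constants $\gamma\ge0$ and $\ell\in\R^N$ may vanish, $\pi$ is Lipschitz
continuous, and $\beta$ is the subdifferential of a convex function $\hb$.
For $N=1$ the examples to keep in mind are
\begin{equation}\label{pot}
 \hb=I_{[-1,+\infty)},\qquad \hb=I_{[-1,1]},\qquad
 \hb(r)=(1+r)\ln(1+r)+(1-r)\ln(1-r),
\end{equation}
where $I$ denotes an indicator function and the last potential equals $+\infty$
outside $[-1,1]$.

If $\ell=0$, $\gamma=0$ and $\pi=0$, the first choice in \eqref{pot} turns
\eqref{I2} into the obstacle problem for the wave equation: $\ph$ is the height of
a membrane and $-\xi$ is the force exerted by the obstacle. The other two choices
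give a phase field system of Caginalp type, in which $\theta$ is the temperature
and the order parameter $\ph$ has inertia.

The obstacle problem for the vibrating string, $d=1$, has been studied since the
work of Amerio and Prouse \cite{AP} and Schatzman \cite{Sch}; see also
\cite{BS,Mar,FF}. In higher dimension, existence is known for the wave equation
with an obstacle acting only on the boundary \cite{LS,Kim}, and for interior
constraints when a strong damping such as $-\Delta\dt\ph$ is added
\cite{JMNS,BRSS}. The phase field system with a singular potential was solved in
\cite{GMPZ} for a sufficiently small inertial coefficient. For the undamped
obstacle problem in any dimension, Bonafini, Novaga and Orlandi \cite{BNO}
constructed functions that stay above the obstacle and satisfy
$\dt^2\ph-\Delta\ph\ge0$ and an energy inequality; see also \cite{BLNO}.
Their notion of solution does not require the force to vanish away from the
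contact set. As far as we know, the existence of solutions satisfying this last
condition, and more generally the inclusion in \eqref{I2}, has remained open for
$d\ge2$. We prove it in every dimension, for a class of potentials that contains
\eqref{pot} and their vector-valued analogues.

\paragraph{The difficulty.}
Replace $\beta$ by its Yosida approximation $\beta_\eps$. The solutions $\ph_\eps$
are bounded in $H^1$ of space-time, and $\xi_\eps=\beta_\eps(\ph_\eps)$ is locally
bounded in $L^1$. If $d=1$, then $\ph_\eps$ converges uniformly, which identifies
the limit of $\xi_\eps$. If $d\ge2$, the bounds allow $\ph_\eps$ to reach the
obstacle along many thin spikes. These disappear in the weak limit, but the force
they transmit might survive, as happens in perforated domains \cite{CM}.
Monotonicity alone does not exclude this, because the form
$|\nabla\ph|^2-|\dt\ph|^2$ is indefinite.

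\paragraph{The method.}
Our argument loosely resembles an idea of Colli, Gilardi, Rocca and Sprekels \cite{CGRS}.
In a vanishing viscosity limit for a Cahn--Hilliard type system, they lose control
of the time derivative of two unknowns. They observe that a combination of the two
still obeys a balance law with bounded terms and is therefore compact. They then
return to the single unknowns by means of the monotonicity of the graph.

We make two analogous moves with a quadratic combination, the stress--energy tensor,
whose balance law does not contain $\xi_\eps$. The role of the Aubin--Lions lemma is
taken by Serre's compensated integrability theorem \cite{Ser}. Monotonicity shows
that the spikes contribute a nonnegative pressure to the tensor, and Serre's theorem
prevents this pressure from concentrating. The sign is available only after a blow-up,
so we gain information at one scale at a time. An iteration over all scales then
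shows that the pressure can never become concentrated enough to sustain a spike.

The sign of the pressure is the one behind Morawetz's inequality \cite{Mor}.
Defect measures of a stress--energy tensor appear in \cite{Lin}, and the fact that
divergence-free tensors of full rank do not concentrate is also a consequence
of \cite{DR}. The new steps are Lemmas \ref{one} and \ref{iter}.

\paragraph{Plan of the paper.}
Section \ref{S2} contains the assumptions and the results. A local stability theorem
is proved in Section \ref{S3} and applied to \eqref{I1}--\eqref{I4} in
Section \ref{S4}.

\section{Statement of the problem and results}\label{S2}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded smooth domain and let $T>0$. We put
\[
 Q:=(0,T)\times\Omega,\qquad n:=d+1,\qquad q:=\frac n{n-1},
\]
and we define $Q_*:=[0,T)\times\overline\Omega$ in the Neumann case and
$Q_*:=[0,T)\times\Omega$ in the Dirichlet case. Points of $\R^n$ are written
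$z=(t,x)$, and $B_r(z)$ is the open ball of $\R^n$. The symbols $D$ and $\Div$
refer to all $n$ variables, while $\nabla$ refers to $x$ only. We omit the target
space $\R^N$ from the names of function spaces.

On the structure we assume that $\gamma\ge0$, $\ell\in\R^N$, and
\begin{align}
 &\hb:\R^N\to[0,+\infty]\text{ is convex and l.s.c.},\quad \hb(0)=0,\quad
   0\in\operatorname{int}\dom\hb, \label{H1}\\
 &\text{the restriction of $\hb$ to $K:=\overline{\dom\hb}$ is continuous into }
   [0,+\infty], \label{H2}\\
 &\text{$K$ is bounded, or $\hb$ is bounded on $K$}, \label{H3}\\
 &\text{$\widehat\pi\in C^1(\R^N)$ has a Lipschitz continuous gradient $\pi$}.
   \label{H4}
\end{align}
Condition \eqref{H2} is automatic if $N=1$. Thus every scalar convex potential with
bounded domain that satisfies \eqref{H1} is admitted. So is the indicator function
of any closed convex neighborhood of $0$ in $\R^N$. The data satisfy
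\begin{equation}\label{H5}
 \theta_0,\ph_1\in L^2(\Omega),\qquad \ph_0\in H^1(\Omega),\qquad
 \hb(\ph_0)\in L^1(\Omega),\qquad f\in L^2(Q).
\end{equation}

Because of impacts, $\xi$ is in general a measure, and $\ph$ has to be evaluated on
Lebesgue null sets. By capacity we mean the $H^1$ capacity in $\R^n$. If
$\ph\in H^1(Q)$, then for every $z\in\overline Q$ outside a set of capacity zero
there is a value $\widetilde\ph(z)$ with
\[
 \lim_{r\searrow0}r^{-n}\int_{B_r(z)\cap Q}|\ph-\widetilde\ph(z)|=0 .
\]
This follows by extension from \cite[Section~4.8]{EG}. We write the Lebesgue
decomposition of a vector measure as $\xi=\xi_a\,dz+\mathbf n\,|\xi_s|$, with
$|\mathbf n|=1$. A solution is a triplet $(\theta,\ph,\xi)$ such that
\begin{align}
 &\theta\in H^1(0,T;H^1(\Omega)^*)\cap L^2(0,T;H^1(\Omega)), \label{R1}\\
 &\ph\in W^{1,\infty}(0,T;L^2(\Omega))\cap L^\infty(0,T;H^1(\Omega)),\qquad
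  \hb(\ph)\in L^\infty(0,T;L^1(\Omega)), \label{R2}\\
 &\text{$\xi$ is a Radon measure on $Q_*$ that vanishes on sets of capacity zero},
 \label{R3}
\end{align}
and such that, with $g:=f+\ell\theta-\gamma\dt\ph-\pi(\ph)$,
\begin{align}
 &\langle\dt(\theta+\ell\cdot\ph),v\rangle+\int_\Omega\nabla\theta\cdot\nabla v=0
  \quad\text{for all $v\in H^1(\Omega)$, a.e.\ in $(0,T)$}, \label{P1}\\
 &\int_Q(\nabla\ph:\nabla v-\dt\ph\cdot\dt v)+\int_{Q_*}v\cdot d\xi
  =\int_Q g\cdot v+\int_\Omega\ph_1\cdot v(0)
  \quad\text{for all $v\in C^1_c(Q_*)$}, \label{P2}\\
 &\xi_a\in\beta(\ph)\quad\text{a.e.\ in }Q, \label{P3}\\
 &\mathbf n\cdot(y-\widetilde\ph)\le0
  \quad\text{for all $y\in K$, \ $|\xi_s|$-a.e.}, \label{P4}\\
 &\theta(0)=\theta_0,\quad\ph(0)=\ph_0,\quad\text{and}\quad
  \ph=\ph_0\text{ on $\Gamma$ in the Dirichlet case}. \label{P5}
\end{align}
Conditions \eqref{P3}--\eqref{P4} are the usual meaning of $\xi\in\beta(\ph)$ in
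Sobolev duality, cf.\ \cite{Bre2}. By \eqref{P4}, the singular part of $\xi$ is
carried by the set $\{\widetilde\ph\in\partial K\}$ and is normal to $K$.
This also applies to an impact at $t=0$.

For $\eps\in(0,1)$, let $J_\eps$, $\beta_\eps$ and $\hb_\eps$ be the resolvent, the
Yosida approximation and the Moreau envelope (see \cite{Bre1}). The function
$\beta_\eps+\pi$ is Lipschitz continuous. Hence problem \eqref{I1}--\eqref{I4} with
$\beta_\eps$ in place of $\beta$ has a unique solution $(\theta_\eps,\ph_\eps)$ with
$\theta_\eps$ as in \eqref{R1} and
$\ph_\eps\in C^1([0,T];L^2(\Omega))\cap C^0([0,T];H^1(\Omega))$.

\begin{theorem}\label{main}
Assume \eqref{H1}--\eqref{H5}. Every sequence $\eps\searrow0$ has a subsequence
along which
\begin{align*}
 &\theta_\eps\to\theta &&\text{weakly in the space in \eqref{R1}},\\
 &\ph_\eps\to\ph &&\text{weakly star in }
   W^{1,\infty}(0,T;L^2(\Omega))\cap L^\infty(0,T;H^1(\Omega)),\\
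 &\beta_\eps(\ph_\eps)\to\xi &&\text{weakly star as Radon measures on }Q_*.
\end{align*}
Every such limit satisfies \eqref{R1}--\eqref{P5} and, for a.a.\ $t\in(0,T)$,
\begin{equation}\label{energy}
 \mathcal H(t)+\int_0^t\!\!\int_\Omega\bigl(|\nabla\theta|^2+\gamma|\dt\ph|^2\bigr)
 \le\mathcal H_0+\int_0^t\!\!\int_\Omega f\cdot\dt\ph .
\end{equation}
Here
$\mathcal H:=\int_\Omega\bigl(\frac12\theta^2+\frac12|\dt\ph|^2+\frac12|\nabla\ph|^2
+\hb(\ph)+\widehat\pi(\ph)\bigr)$,
and $\mathcal H_0$ is the same integral computed from the initial data.
\end{theorem}

In particular, let $\psi\in H^2(\Omega)$ be an obstacle and let
$u_0\in H^1(\Omega)$, $u_0\ge\psi$, and $u_1\in L^2(\Omega)$. We apply the theorem
to $\ph=u-\psi-1$, with the first potential in \eqref{pot} and the source
$f+\Delta\psi$. This gives a membrane with clamped boundary and data $(u_0,u_1)$
such that
\[
 u\ge\psi,\qquad \lambda:=\dt^2u-\Delta u-f\ge0,\qquad
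 \lambda\bigl(\{\widetilde{u-\psi}>0\}\bigr)=0 .
\]
Our solutions also solve the problem in the form of a variational inequality.

\begin{theorem}\label{VI}
Let $(\theta,\ph,\xi)$ satisfy \eqref{R1}--\eqref{P5}. Let $v\in H^1(Q)$ with
$\hb(v)\in L^1(Q)$. Assume that $w:=v-\ph$ vanishes at $t=T$ and, in the Dirichlet
case, on $(0,T)\times\Gamma$. Then
\[
 \int_Q\bigl(\nabla\ph:\nabla w-\dt\ph\cdot\dt w+\hb(v)-\hb(\ph)\bigr)
 \ge\int_Qg\cdot w+\int_\Omega\ph_1\cdot w(0).
\]
\end{theorem}

\begin{example}
As is well known, uniqueness fails unless an impact law is prescribed. Take the
Neumann problem with $N=1$, $\hb=I_{[-1,1]}$, $T=2$, $\ph_1=1$, and all other
coefficients and data equal to zero. For every $a\in[0,1]$, the choice $\theta=0$,
$\ph=\min\{t,1-a(t-1)\}$ and $\xi=(1+a)\delta_{\{t=1\}}$ gives a solution
satisfying \eqref{energy}. We make no claim about the impact law selected by the
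limit; in particular, we do not prove equality in \eqref{energy}.
\end{example}

The core of the paper is the following local result. Let $U\subset\R^n$ be open and
bounded, and let $G=\diag(-1,\mathbb A)$. Here $\mathbb A$ is a Lipschitz continuous
field of symmetric $d\times d$ matrices on $U$ with
$\Lambda^{-1}I\le\mathbb A\le\Lambda I$. We consider the equation
\begin{equation}\label{loc}
 -\Div(G\,Du)+\beta_\eps(u)=g\quad\text{in }\mathcal D'(U),\qquad
 u\in H^1(U),\quad g\in L^2(U).
\end{equation}

\begin{theorem}\label{stab}
Assume \eqref{H1}--\eqref{H3}. Let $(u_\eps,g_\eps)$ solve \eqref{loc} along a
sequence $\eps\searrow0$. Suppose that $u_\eps\to u$ weakly in $H^1(U)$ and that
$g_\eps$ is bounded in $L^2(U)$. Then:

\noindent i) $\beta_\eps(u_\eps)$ is bounded in $L^1_{\rm loc}(U)$;

\noindent ii) if $E\subset U$ is open and $1_E\,\beta_\eps(u_\eps)$ converges weakly
star to a Radon measure $\xi$ on $U$ that vanishes on sets of capacity zero, then
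$\xi_a\in\beta(u)$ a.e.\ in $E$, and $\mathbf n\cdot(y-\widetilde u)\le0$ for all
$y\in K$, $|\xi_s|$-a.e.
\end{theorem}

We close this section with some tools. For $y\in\R^N$, write $J=J_\eps y$ and
$\zeta=\beta_\eps(y)=\nabla\hb_\eps(y)$. Then $\zeta\in\beta(J)$, so that
\begin{gather}
 y=J+\eps\zeta,\qquad \hb_\eps(y)=\hb(J)+\tfrac\eps2|\zeta|^2\le\hb(y), \label{Y1}\\
 \hb(J)+\zeta\cdot(v-J)\le\hb(v)\quad\text{for all }v\in\R^N. \label{Y2}
\end{gather}
Taking $v=0$ in \eqref{Y2}, and then $v=\rho\zeta/|\zeta|$ with a fixed small
$\rho>0$, we get
\begin{equation}\label{Y3}
 0\le\hb(J)\le\ze ta\cdot J,\qquad \hb_\eps(y)\le\zeta\cdot y,\qquad
 |\zeta|\le c\,(1+\zeta\cdot y).
\end{equation}
Moreover, for every $\lambda>0$ there is $c_\lambda$, independent of $\eps$ and $y$,
such that
\begin{equation}\label{Y4}
 \hb(J)\le\lambda|\zeta|+c_\lambda .
\end{equation}
This is obvious if $\hb$ is bounded on $K$. If $K$ is bounded, take $v=(1-\tau)J$ in
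\eqref{Y2} with $\tau>0$ small, and note that $(1-\tau)K$ is a compact subset of the
interior of $\dom\hb$.

We use the Besicovitch covering and differentiation theorems, and the fact that sets
of finite $\mathcal H^{n-2}$ measure have capacity zero
\cite[Sections~1.5, 1.6 and~4.7]{EG}. Finally, we need the following result of
Serre \cite{Ser}.

\begin{theorem}\label{serre}
If $S$ is a smooth, compactly supported field of symmetric positive semidefinite
$n\times n$ matrices on $\R^n$, then
\[
 \int_{\R^n}(\det S)^{1/(n-1)}\le c_n\Bigl(\int_{\R^n}|\Div S|\Bigr)^{n/(n-1)}.
\]
\end{theorem}

The letter $c$ denotes constants that may change from line to line and never depend
on $\eps$. We specify their dependence where it matters.

\section{Proof of Theorem \ref{stab}}\label{S3}

Fix $k\in K$. Given a solution of \eqref{loc}, we set $\zeta:=\beta_\eps(u)$,
$J:=J_\eps u$ and
\[
 m:=1+|Du|^2+|g|^2+|\zeta|+\zeta\cdot u,\qquad
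 s:=\bigl(\zeta\cdot(J-k)\bigr)^+ .
\]
We denote by $\mu$ and $\sigma$ the measures with densities $m$ and $s$.
By \eqref{Y1} and \eqref{Y3},
\begin{equation}\label{sm}
 |\zeta\cdot(J-k)|\le(1+|k|)\,m\qquad\text{and}\qquad s\le|u-k|\,m .
\end{equation}
Let $u_{z,r}$ be the mean of $u$ over $B_r(z)$, and let
\[
 e(z,r):=r^{2-n}\mu(B_r(z)).
\]
We shall show that $\sigma$ is negligible compared with $\mu$ on balls where
$e(z,r)$ is small and $u_{z,r}$ is close to $k$.

\step{The stress--energy tensor}
Let $M[u]$ be the $n\times n$ matrix with entries $\partial_au\cdot\partial_bu$,
and define
\[
 T_G[u]:=G\,M[u]\,G-\tfrac12\tr(G\,M[u])\,G,\qquad
 \mathcal T:=T_G[u]-\hb_\eps(u)\,G .
\]
If $u$ is smooth and $h=\Div(G\,Du)$, the product rule gives
\begin{equation}\label{divT}
 (\Div T_G[u])^a=\sum_b G^{ab}\,h\cdot\partial_bu+R^a ,
\end{equation}
where $R$ is a sum of terms of the form $G\,DG\,M[u]$. The identity remains true if
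$u\in H^1$ and $h\in L^2$. Indeed, by Friedrichs' commutator lemma, the
mollifications $u^\tau$ of $u$ satisfy $\Div(G\,Du^\tau)\to h$ in $L^2_{\rm loc}$.

For a solution of \eqref{loc} we have $h=\zeta-g$ and
$\zeta\cdot\partial_bu=\partial_b\hb_\eps(u)$. Thus $\zeta$ cancels in
$\Div\mathcal T$, and \eqref{Y3} yields
\begin{equation}\label{balance}
 |\mathcal T|+|\Div\mathcal T|\le c\,m .
\end{equation}
The tensor $\mathcal T$ need not be positive semidefinite. The next lemma will show
that its defect in a blow-up limit is.

\begin{lemma}\label{alg}
Let $G_0$ be a symmetric matrix with one negative and $d$ positive eigenvalues.
Let $M\ge0$ be a symmetric matrix and let $p\ge0$ satisfy $\tr(G_0M)\le-2p$. Then
$S:=G_0MG_0+p\,G_0$ is positive semidefinite and $\det S\ge|\det G_0|\,p^n$.
\end{lemma}

\begin{proof}
There is a matrix $M_0>0$ with $\tr(G_0M_0)\le0$. Replacing $M$ by $M+\tau M_0$ and
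letting $\tau\searrow0$, we may assume that $M>0$. Then there is an invertible $P$
such that
\[
 P^{\mathsf T}G_0^{-1}P=\diag(-1,1,\dots,1),\qquad
 P^{\mathsf T}MP=\diag(\nu_0,\dots,\nu_d),\qquad \nu_a>0 .
\]
We have $\tr(G_0M)=-\nu_0+\nu_1+\dots+\nu_d$, so that $\nu_0\ge2p$. Consequently,
\[
 P^{\mathsf T}(M+p\,G_0^{-1})P=\diag(\nu_0-p,\nu_1+p,\dots,\nu_d+p)\ge p\,I .
\]
Since $S=G_0(M+p\,G_0^{-1})G_0$ and $(\det P)^2=|\det G_0|$, both claims follow.
\end{proof}

\step{First estimate: a single scale}
We call a set $\rho$-separated if the mutual distances of its points are at
least $\rho$. In the next lemma it is essential that $C_*$ does not depend
on $\kappa$.

\begin{lemma}\label{one}
There is a constant $C_*$, depending only on $n$ and $\Lambda$, with the following
property. For every $k\in K$ and $\kappa\in(0,1/8]$ there is $\eta>0$ such that, if
$u$ solves \eqref{loc}, $B_r(z)\subset U$ and
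\begin{equation}\label{small}
 \eps+e(z,r)+|u_{z,r}-k|\le\eta ,
\end{equation}
then every $(\kappa r/4)$-separated set $Z\subset B_{r/4}(z)$ satisfies
\begin{equation}\label{onestep}
 \sum_{z'\in Z}\sigma(B_{\kappa r}(z'))^q\le\bigl(C_*\,\kappa\,\mu(B_r(z))\bigr)^q .
\end{equation}
\end{lemma}

\begin{proof}
Fix $k$ and $\kappa$. Consider a sequence of solutions $(\eps_j,u_j,g_j)$, of balls
$B_{r_j}(z_j)$ and of sets $Z_j$ as in the statement, for which the left-hand side of
\eqref{small} tends to zero. We prove that, along a subsequence,
\begin{equation}\label{claim}
 \limsup_{j\to\infty}\ \mu_j(B_{r_j}(z_j))^{-q}
 \sum_{z'\in Z_j}\sigma_j(B_{\kappa r_j}(z'))^q\le(c_0\kappa)^q,
\end{equation}
with $c_0=c_0(n,\Lambda)$. The lemma then follows by contradiction, with $C_*=2c_0$.
We extract subsequences without further notice.

\smallskip\noindent\emph{Rescaling.}
We regard $u_j,g_j,\zeta_j,J_j,m_j,s_j$ and $\mathcal T_j$ as functions of
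$y\in B_1:=B_1(0)$ by composing them with $y\mapsto z_j+r_jy$, and we put
$G_j(y):=G(z_j+r_jy)$. Let $\bar u_j$ be the mean of $u_j$ over $B_1$ and let
\[
 \Theta_j:=\int_{B_1}m_j\,dy\ge|B_1|,\qquad
 w_j:=\frac{u_j-\bar u_j}{r_j\,\Theta_j^{1/2}} .
\]
By assumption, $r_j^2\Theta_j\to0$ and $\bar u_j\to k$. In particular $r_j\to0$, and
we may assume that $G_j$ converges uniformly to a constant matrix $G_0$.
As $\int_{B_1}|Dw_j|^2\le1$, we may also assume that $w_j\to w$ weakly in $H^1(B_1)$
and strongly in $L^2(B_1)$. The rescaled equation is
\begin{equation}\label{wj}
 -\Div(G_jDw_j)=r_j\Theta_j^{-1/2}g_j-r_j\Theta_j^{-1/2}\zeta_j .
\end{equation}
The first term on the right has $L^2$ norm at most $r_j$. The second has $L^1$ norm
at most $r_j\Theta_j^{1/2}$. Hence $\Div(G_0Dw)=0$, and \eqref{divT} gives
\begin{equation}\label{free}
 \Div T_{G_0}[w]=0 .
\end{equation}
Define measures $M$, $p$ and $\Phi$ on $B_1$ by the weak star limits
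\[
 M[w_j]\to M[w]+M,\qquad
 \frac{\zeta_j\cdot(J_j-k)}{\Theta_j}\to2p,\qquad
 \frac{\eps_j|\zeta_j|^2}{\Theta_j}\to2\Phi .
\]
Then $\Phi\ge0$. Moreover, $M$ is the limit of $M[w_j-w]$, so that $M\ge0$, and
$\tr M(B_1)\le1$.

\smallskip\noindent\emph{The sign of the pressure.}
We claim that, for some constant $b$,
\begin{equation}\label{sign}
 \frac{\hb(J_j)}{\Theta_j}\to b\qquad\text{and}\qquad
 \frac{(\zeta_j\cdot(J_j-k))^-}{\Theta_j}\to0\qquad\text{in }L^1(B_1).
\end{equation}
Suppose first that $\Theta_j\to\infty$. The first convergence, with $b=0$, follows
from \eqref{Y4}. For every $v\in\dom\hb$, inequality \eqref{Y2} gives
$\zeta_j\cdot(J_j-k)\ge-\hb(v)-|v-k|\,|\zeta_j|$. As $v$ can be taken arbitrarily
close to $k$, the second convergence follows.

Suppose now that $\Theta_j$ has a finite limit. Then $u_j\to k$ in $L^2(B_1)$ and
$\eps_j\zeta_j\to0$ in $L^1(B_1)$. Thus $J_j\to k$ in measure, and
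$\hb(J_j)\to\hb(k)$ in measure by \eqref{H2}. By \eqref{Y4}, the functions
$\hb(J_j)$ are equi-integrable. Hence $\hb(k)$ is finite and the convergence holds in
$L^1(B_1)$. Since $\zeta_j\cdot(J_j-k)\ge\hb(J_j)-\hb(k)$ by \eqref{Y2}, we obtain
\eqref{sign} in this case as well.

It follows from \eqref{sign} that
\begin{equation}\label{ppos}
 s_j/\Theta_j\to2p\ge0\quad\text{weakly star}.
\end{equation}

\smallskip\noindent\emph{The defect tensor.}
Let $\chi\in C_c^\infty(B_1)$. We test \eqref{wj} by $\chi w_j$, pass to the limit,
and subtract the equation for $w$ tested by $\chi w$. This gives
\[
 \int\chi\,d\tr(G_0M)
 =-\lim_{j\to\infty}\int\chi\,\frac{\zeta_j\cdot(u_j-\bar u_j)}{\Theta_j}\,dy .
\]
Here $\bar u_j$ can be replaced by $k$, because $\int|\zeta_j|\le\Theta_j$. Using
\eqref{Y1}, we find
\begin{equation}\label{trace}
 \tr(G_0M)=-2p-2\Phi\le-2p .
\end{equation}
Next, $\mathcal T_j/\Theta_j=T_{G_j}[w_j]-\Theta_j^{-1}\hb_{\eps_j}(u_j)\,G_j$.
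By \eqref{Y1}, \eqref{sign} and \eqref{trace}, this tensor converges weakly star to
\[
 T_{G_0}[w]+G_0MG_0-\bigl(\tfrac12\tr(G_0M)+\Phi+b\bigr)G_0
 =T_{G_0}[w]-b\,G_0+S,
\]
where $S:=G_0MG_0+p\,G_0$. By \eqref{balance}, the divergence of
$\mathcal T_j/\Theta_j$ with respect to $y$ has $L^1$ norm at most $c\,r_j$.
Together with \eqref{free}, this shows that
\[
 \Div S=0\quad\text{in }B_1 .
\]
Also, $|S|(B_1)\le c(n,\Lambda)$, by \eqref{trace} and the bound on $\tr M$.

\smallskip\noindent\emph{Higher integrability.}
Let $M^\tau,p^\tau,S^\tau$ be mollifications with a nonnegative kernel, defined on
$B_{3/4}$. The inequalities $M\ge0$, $p\ge0$ and \eqref{trace} are preserved by
mollification. So Lemma \ref{alg} gives $S^\tau\ge0$ and
$\det S^\tau\ge\Lambda^{-d}(p^\tau)^n$. We apply Theorem \ref{serre} to
$\chi S^\tau$, where $0\le\chi\in C^\infty_c(B_{3/4})$ equals $1$ on $B_{1/2}$.
Since $\Div(\chi S^\tau)=S^\tau D\chi$, we obtain on letting $\tau\searrow0$ that
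\begin{equation}\label{Lq}
 p\in L^q(B_{1/2}),\qquad \|p\|_{L^q(B_{1/2})}\le c(n,\Lambda).
\end{equation}
The rescaled sets $Z_j$ have bounded cardinality. We may assume that they converge to
a $(\kappa/4)$-separated set $Y\subset\overline{B_{1/4}}$. The closed balls
$\overline{B_\kappa(y)}$, $y\in Y$, lie in $B_{1/2}$, and their overlap is bounded by
a constant depending only on $n$. By \eqref{ppos}, H\"older's inequality and the
identity $n(q-1)=q$, the left-hand side of \eqref{claim} is at most
\[
 \sum_{y\in Y}\Bigl(2\int_{B_\kappa(y)}p\Bigr)^q
 \le c(n)\,\kappa^q\sum_{y\in Y}\int_{B_\kappa(y)}p^q\le(c_0\kappa)^q .\qedhere
\]
\end{proof}

\step{Second estimate: iteration over the scales}
We combine Lemma \ref{one} with a stopping time argument.

\begin{lemma}\label{iter}
For every $k\in K$ and $\delta\in(0,1)$ there is $\eta_0>0$ such that, if $u$ solves
\eqref{loc}, $B_R(z_0)\subset U$ and
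$\eps+e(z_0,R)+|u_{z_0,R}-k|\le\eta_0$, then
\[
 \sigma(B_{R/2}(z_0))\le c(n)\,(1+|k|)\,\delta\,\mu(B_R(z_0)).
\]
\end{lemma}

\begin{proof}
Since $q>1$, we can fix $\kappa\in(0,1/8]$ and $L\ge1$ such that
\begin{equation}\label{kappa}
 (C_*\kappa/\delta)^q\le\kappa/2\qquad\text{and}\qquad L^{1-q}\le\delta .
\end{equation}
Let $\eta$ be given by Lemma \ref{one}. Put $\mu_0:=\mu(B_R(z_0))$ and
$r_j:=\kappa^jR/2$, and define
\begin{align*}
 A_0&:=\bigl\{z\in B_{R/2}(z_0):\ \sigma(B_r(z))\ge\delta\,\mu(B_r(z))
       \text{ for all }0<r\le R/2\bigr\},\\
 A_j&:=\bigl\{z\in A_{j-1}:\ \mu(B_{r_j}(z))\le L\,\kappa^{j(n-1)}\mu_0\bigr\},
       \qquad j\ge1 .
\end{align*}
Each point of $B_{R/2}(z_0)\setminus A_0$ is the center of a ball contained in
$B_R(z_0)$ on which $\sigma<\delta\mu$. The Besicovitch covering theorem gives
\begin{equation}\label{bad}
 \sigma\bigl(B_{R/2}(z_0)\setminus A_0\bigr)\le c(n)\,\delta\,\mu_0 .
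\end{equation}
It remains to estimate $\mu(A_0)$.

\smallskip\noindent\emph{Lemma \ref{one} applies at the points of $A_j$.}
If $z\in A_j$ and $0\le i\le j$, then
\[
 e(z,r_i)\le2^{n-2}L\,\kappa^i\,e(z_0,R).
\]
By Poincar\'e's inequality, we have $|u_{z,r_0}-u_{z_0,R}|\le c\,e(z_0,R)^{1/2}$ and
$|u_{z,r_{i+1}}-u_{z,r_i}|\le c\,\kappa^{-n}e(z,r_i)^{1/2}$. Summing a geometric
series, we see that $\eta_0$ can be chosen, independently of $j$, so that
\begin{equation}\label{alive}
 \eps+e(z,r_j)+|u_{z,r_j}-k|\le\min\{\eta,\delta/2\}
 \quad\text{for all $j\ge0$ and $z\in A_j$}.
\end{equation}

\smallskip\noindent\emph{The set $\bigcap_jA_j$ is negligible.}
Suppose that it contains a Lebesgue point $z$ of $u$, $m$ and $s$. Then
$|u(z)-k|\le\delta/2$ by \eqref{alive}, so that $s(z)\le\delta\,m(z)/2$ by
\eqref{sm}. But $z\in A_0$ implies $s(z)\ge\delta\,m(z)$, a contradiction. Since
$\mu$ is absolutely continuous, we conclude that $\mu(\bigcap_jA_j)=0$.

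\smallskip\noindent\emph{Few points are stopped.}
Put $A_{-1}:=A_0$. We claim that, for every $j\ge0$ and every $(r_j/4)$-separated
set $Z\subset A_{j-1}$,
\begin{equation}\label{ind}
 \sum_{z\in Z}\mu(B_{r_j}(z))^q\le c(n)\,(\kappa/2)^j\,\mu_0^q .
\end{equation}
For $j=0$ this holds because $Z$ has at most $c(n)$ points. Assume it for some $j$,
and let $Z\subset A_j$ be $(r_{j+1}/4)$-separated. Choose a maximal
$(r_j/4)$-separated set $Y\subset A_j$. The balls $B_{r_j/4}(y)$, $y\in Y$, cover
$A_j$. We use the inclusion $Z\subset A_0$ and then apply Lemma \ref{one} on each
ball $B_{r_j}(y)$, as \eqref{alive} permits. This gives
\begin{align*}
 \sum_{z\in Z}\mu(B_{r_{j+1}}(z))^q
 &\le\delta^{-q}\sum_{y\in Y}\ \sum_{z\in Z\cap B_{r_j/4}(y)}
      \sigma(B_{\kappa r_j}(z))^q\\
 &\le(C_*\kappa/\delta)^q\sum_{y\in Y}\mu(B_{r_j}(y))^q .
\end{align*}
By \eqref{kappa}, this proves \eqref{ind} for $j+1$, with the same constant.

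Now let $j\ge1$, and let $Z$ be a maximal $(r_j/4)$-separated subset of
$A_{j-1}\setminus A_j$. Its points satisfy
$\mu(B_{r_j}(z))>L\kappa^{j(n-1)}\mu_0$. Since $(n-1)(q-1)=1$, we infer from
\eqref{ind} that
\begin{align*}
 \mu(A_{j-1}\setminus A_j)&\le\sum_{z\in Z}\mu(B_{r_j}(z))
 \le\bigl(L\kappa^{j(n-1)}\mu_0\bigr)^{1-q}\sum_{z\in Z}\mu(B_{r_j}(z))^q\\
 &\le c(n)\,L^{1-q}\,2^{-j}\mu_0 .
\end{align*}
Summing over $j$ yields $\mu(A_0)\le c(n)\,\delta\,\mu_0$. The lemma follows from
this bound, \eqref{sm} and \eqref{bad}.
\end{proof}

\step{Conclusion of the proof}
We attach the index $\eps$ to $\zeta$, $m$, $\mu$ and $\sigma$, and we write
$j_\eps:=J_\eps u_\eps$. Testing \eqref{loc} by $\chi u_\eps$, with
$0\le\chi\in C_c^\infty(U)$, shows that $\zeta_\eps\cdot u_\eps$ is bounded in
$L^1_{\rm loc}(U)$. By \eqref{Y3}, so are $\zeta_\eps$ and $m_\eps$. This proves i).

By \eqref{Y1}, we also have $j_\eps\to u$ in $L^1_{\rm loc}(U)$. Hence $u\in K$ a.e.,
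and $\hb(u)\in L^1_{\rm loc}(U)$ by \eqref{Y3} and Fatou's lemma. Along a
subsequence,
\[
 \mu_\eps\to\mu\qquad\text{and}\qquad 1_E\,\zeta_\eps\cdot j_\eps\to\omega
\]
as Radon measures on $U$. The limit $\mu$ dominates $|\xi|$, $\omega$ and the
Lebesgue measure. From \eqref{Y2} and Fatou's lemma we obtain
\begin{equation}\label{minty}
 v\cdot\xi-\omega\le1_E\bigl(\hb(v)-\hb(u)\bigr)\,dz
 \quad\text{for every }v\in\dom\hb .
\end{equation}

Let $\mathcal R$ be the set of points $z\in U$ at which $\widetilde u(z)$ exists and
$r^{2-n}\mu(B_r(z))\to0$ as $r\searrow0$. By Vitali's covering lemma, for each $a>0$
the set where the upper limit of this quantity exceeds $a$ has locally finite
$\mathcal H^{n-2}$ measure. Therefore $U\setminus\mathcal R$ has capacity zero. It is
thus negligible both for $|\xi|$ and for the Lebesgue measure.

Fix $z\in\mathcal R$ and $\delta\in(0,1)$, and take $k:=\widetilde u(z)\in K$. If $r$
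is small, the hypothesis of Lemma \ref{iter} holds on $B_{2r}(z)$ for all
sufficiently small $\eps$. Since $1_E\,\zeta_\eps\cdot(j_\eps-k)$ is bounded above by
the density of $\sigma_\eps$, we get
\begin{equation}\label{dens}
 (\omega-k\cdot\xi)(B_r(z))\le c(n)\,(1+|k|)\,\delta\,\mu(B_{3r}(z))
 \quad\text{for all small }r .
\end{equation}
There are arbitrarily small radii such that
$\mu(B_{3r}(z))\le3^{n+1}\mu(B_r(z))$. Otherwise $\mu(B_r(z))$ would be
$O(r^{n+1})$, while $\mu$ dominates the Lebesgue measure. We divide \eqref{dens} by
$\mu(B_r(z))$, let $r\searrow0$ along these radii, and then let $\delta\searrow0$.
The differentiation theorem gives
\[
 \frac{d\omega}{d\mu}\le\widetilde u\cdot\frac{d\xi}{d\mu}
 \quad\text{$\mu$-a.e.\ in }\mathcal R .
\]
We insert this in \eqref{minty} and separate the absolutely continuous and singular
parts. For all $v$ in a countable dense subset of $\dom\hb$, we obtain
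\[
 \xi_a\cdot(v-u)\le\hb(v)-\hb(u)\quad\text{a.e.\ in }E,\qquad
 \mathbf n\cdot(v-\widetilde u)\le0\quad|\xi_s|\text{-a.e.}
\]
By \eqref{H2}, these inequalities extend to all $v\in K$. This proves ii). \qed

\section{Proofs of Theorems \ref{main} and \ref{VI}}\label{S4}

\step{A priori estimate}
The approximating solution satisfies \eqref{energy} as an equality, with $\hb_\eps$
in place of $\hb$. Its initial energy is at most $\mathcal H_0$, by \eqref{Y1}.
Since $|\widehat\pi(y)|\le c(1+|y|^2)$, Gronwall's lemma gives
\begin{multline}\label{apriori}
 \sup_{[0,T]}\int_\Omega\bigl(\theta_\eps^2+|\dt\ph_\eps|^2+|\ph_\eps|^2
 +|\nabla\ph_\eps|^2+\hb_\eps(\ph_\eps)\bigr)
 +\int_Q|\nabla\theta_\eps|^2\le c .
\end{multline}
Equation \eqref{I1} then bounds $\dt\theta_\eps$ in $L^2(0,T;H^1(\Omega)^*)$.
Moreover, the function
$g_\eps:=f+\ell\theta_\eps-\gamma\dt\ph_\eps-\pi(\ph_\eps)$ is bounded in $L^2(Q)$.

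\step{Reduction to the local equation}
To include the initial time, we extend $\ph_\eps$ to $t\in[-1,0]$. We do so by
solving $\dt^2\ph_\eps-\Delta\ph_\eps+\beta_\eps(\ph_\eps)=0$ backward, with the same
boundary condition and the same Cauchy data. The energy of this equation is
conserved, so the extension is bounded in $H^1((-1,T)\times\Omega)$. It solves
\eqref{loc} in $U=(-1,T)\times\Omega$, with $\mathbb A=I$ and $g_\eps=0$ for $t<0$.
With the choice $E=Q$, this covers all of $Q_*$ in the Dirichlet case.

In the Neumann case we also need to cover the points of $[0,T)\times\Gamma$. Let
$y'\mapsto X(y')$ be a local parametrization of $\Gamma$, and let $j(y',\tau)>0$ be
the absolute value of the Jacobian of the map
$(y',\tau)\mapsto X(y')-\tau\,\nu(X(y'))$. We replace $\tau$ by the variable
\[
 y_d:=\int_0^\tau j(y',\tau')\,d\tau' .
\]
This yields a smooth volume preserving chart $\Psi$ from a half ball
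$\{|y|<a,\ y_d>0\}$ onto a portion of $\Omega$ adjacent to $\Gamma$. In this chart
the Laplacian becomes $\operatorname{div}(\mathbb A\nabla\,\cdot\,)$, with
$\mathbb A=(\nabla\Psi^{\mathsf T}\nabla\Psi)^{-1}$.

On $\{y_d=0\}$, the vector $\partial_d\Psi$ is normal to $\Gamma$ and the other
partial derivatives of $\Psi$ are tangent to it. Hence $\mathbb A^{id}=0$ there for
$i<d$. If $\rho$ denotes the reflection across $\{y_d=0\}$, the extension
$\mathbb A(\rho y):=\rho\,\mathbb A(y)\,\rho$ is therefore Lipschitz continuous on
the whole ball. By the Neumann condition, the even extension $u_\eps$ of
$\ph_\eps(t,\Psi(y))$ solves \eqref{loc} in $U=(-1,T)\times\{|y|<a\}$, with the even
extension of $g_\eps$ as right-hand side. In this case we choose
$E=U\cap\{t>0,\ y_d>0\}$.

In both situations, $u_\eps$ is bounded in $H^1(U)$, and $1_E\,\beta_\eps(u_\eps)$ is
the expression of $1_Q\,\beta_\eps(\ph_\eps)$ in the chart. The chart preserves null
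sets, sets of capacity zero and the values $\widetilde\ph$.

\step{Proof of Theorem \ref{main}}
By \eqref{apriori} and part i) of Theorem \ref{stab}, the stated convergences hold
along a subsequence. For any such subsequence, $\ph_\eps\to\ph$ strongly in
$C^0([0,T];L^2(\Omega))$ by the Aubin--Lions lemma. Hence $g_\eps\to g$ weakly in
$L^2(Q)$, and \eqref{P1}, \eqref{P2} and \eqref{P5} follow.

By \eqref{Y1} and \eqref{apriori}, we have $J_\eps\ph_\eps\to\ph$ in $L^2(Q)$, and
$\hb_\eps(\ph_\eps)\ge\hb(J_\eps\ph_\eps)$. We multiply the energy identity by a
nonnegative function of time, integrate, and use lower semicontinuity. This proves
\eqref{energy} and completes the proof of \eqref{R1}--\eqref{R2}.

Next, \eqref{P2} and the trace inequality imply that
\[
 \Bigl|\int_{Q_*}v\cdot d\xi\Bigr|\le c\,\|v\|_{H^1(Q)}
 \quad\text{for all }v\in C_c^1(Q_*).
\]
Let $F\subset Q_*$ be a compact set of capacity zero, and let $O$ be a relatively
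open neighborhood of $F$ with compact closure in $Q_*$. There are functions
$\chi_i\in C_c^1(O)$ such that $0\le\chi_i\le1$, $\chi_i=1$ on $F$, and $\chi_i\to0$
in $H^1(Q)$. Hence $|\xi(F)|\le|\xi|(O\setminus F)$. Shrinking $O$, we get
$\xi(F)=0$, and \eqref{R3} follows by inner regularity.

Finally, in each of the above charts we pass to a further subsequence such that
$u_\eps$ converges weakly in $H^1(U)$. The limit coincides with $\ph$ on $E$.
Part ii) of Theorem \ref{stab} then gives \eqref{P3} and \eqref{P4}. \qed

\step{Proof of Theorem \ref{VI}}
By Hardy's inequality, there are cutoff functions $\chi_i\in C_c^1(Q_*)$ such that
$0\le\chi_i\le1$, $\chi_i\to1$ in $Q$, and $\chi_iw\to w$ in $H^1(Q)$. For $h>0$, put
\[
 \lambda:=\chi_i\min\{1,h/|w|\}\in[0,1].
\]
We extend the bounded function $\min\{1,h/|w|\}\,w$ to an element of
$H^1(\R^n)\cap L^\infty(\R^n)$, mollify it, and multiply by $\chi_i$. The resulting
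functions belong to $C^1_c(Q_*)$ and are uniformly bounded. They converge to
$\lambda w$ in $H^1(Q)$, and pointwise outside a set of capacity zero. In view of
\eqref{R3}, equation \eqref{P2} therefore holds with the test function
$\widetilde{\lambda w}$.

Outside a set of capacity zero, $\widetilde v$ belongs to $K$ and
$\widetilde{\lambda w}$ is a nonnegative multiple of $\widetilde v-\widetilde\ph$.
Hence \eqref{P3} and \eqref{P4} yield
\[
 \int_{Q_*}\widetilde{\lambda w}\cdot d\xi\le\int_Q\lambda\,\bigl(\hb(v)-\hb(\ph)\bigr).
\]
We insert this in \eqref{P2} and let first $h\to\infty$ and then $i\to\infty$.
The assertion follows. \qed

\end{document}
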